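# Sampling polytopes and spectrahedra in a nearly linear number of interior-point steps

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give a reversible Markov chain that samples any polytope or spectrahedron in $\mathbb R^n$ in $\tilde O(n)$ steps from a warm start. The number of constraints and the matrix size enter the step count only logarithmically, and a step costs about as much as a Dikin step. From a cold start we sample a polytope with $m$ facets in $\tilde O(\min\{\sqrt{mn},n^{3/2}\})$ steps. For hyperbolic and general self-concordant barriers we improve Narayanan's warm-start bounds by factors $n$ and $n^2$. The local metric needs no smoothness.

## 1. Results

Throughout, $K\subset\mathbb R^n$ is bounded, open and convex, with $0\in K$ and $-K\subseteq sK$ for a given $s\ge1$. Let $\pi$ be the uniform distribution on $K$. A *warm start* has density at most $M$ relative to $\pi$. A *cold start* is given only the origin. The notation $\tilde O$ hides powers of logarithms of all parameters, including $s$, $M$ and $1/\varepsilon$. The letter $C$ denotes absolute constants, and $\omega$ is the matrix multiplication exponent. We use exact real arithmetic.

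We consider $K=K_\ell\cap K_d\cap K_h\cap K_s$, where

- $K_\ell$ is given by $m$ linear inequalities, with logarithmic barrier $F_\ell$;
- $K_d=\{x:S(x)=S_0+\sum_i x_iS_i\succ0\}$ for given symmetric $k\times k$ matrices, with barrier $F_d=-\log\det S$;
- $K_h$ is an affine section of a hyperbolicity cone, with barrier $F_h=-\log p$ and $\deg p=\nu_h$;
- $K_s$ has a self-concordant barrier $F_s$ with parameter $\nu_s$.

The last two sets are accessed through membership and Hessian oracles. An absent piece has parameter $0$.

### Previous results

The main theorem of Narayanan [N] treats $K_\ell\cap K_h\cap K_s$, with semidefinite constraints counted as hyperbolic. Put
$$\nu_N=m+n\nu_h+n^2\nu_s^2 .$$
His Dikin walk for $F_\ell+nF_h+n^2F_s$ mixes in $\tilde O(n\nu_N)$ steps from a warm start and $\tilde O(n^2\nu_N)$ from a cold start. Kook and Vempala [KV] obtained the warm-start count from a cold start when $K_s$ is absent.

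For polytopes, the best bounds I know are:

- $\tilde O(m)$ from a cold start, by Gu, Shi, Tian and Yang [GSTY], who leave open the extension of their method to barriers with parameter $\tilde O(n)$;
- $\tilde O(m^{1/3}n^{4/3})$ for ideal Riemannian Hamiltonian Monte Carlo [GKV];
- $\tilde O(n^2)$ from a warm start [CK, Lu, SZ], and $\tilde O(n^{41/16})$ from a cold start [K].

For spectrahedra, Song and Zhang [SZ] prove $\tilde O(\psi^*nk)$ from a warm start, where $1\le\psi^*\le n$ is a leverage parameter. Chen and Kook [CK] prove $\tilde O(n^2)$ for truncated semidefinite cones.

### New results

**Theorem 1.** Let $\kappa=n(1+\nu_h+\nu_s^2)$.

1. There is a $\pi$-reversible chain that, from a warm start, is within $\varepsilon$ of $\pi$ in total variation and in $L^2(\pi)$ after $\tilde O(\kappa)$ steps.
2. From a cold start, total variation distance $\varepsilon$ is reached in $\tilde O(\sqrt n\,\kappa)$ steps.
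3. Suppose $K_s$ is absent and values and gradients of $F_h$ are available. Then $\tilde O(\sqrt{\kappa\nu})$ steps suffice from a cold start, where $\nu=m+nk+n\nu_h$.
4. In the setting of [N], using only its oracle for membership and $\nabla^2(F_\ell+nF_h+n^2F_s)$, parts 1 and 2 hold with $\nu_N$ in place of $\kappa$.

A step uses $\tilde O(1)$ oracle calls, $\tilde O(1)$ eigendecompositions of $k\times k$ matrices, and $\tilde O(n^\omega+mn^{\omega-1}+nk^\omega+n^{\omega-1}k^2)$ further operations.

Up to logarithms, the step counts compare as follows.

| Body | Previous best, even from a warm start | New, warm | New, cold |
|---|---|---|---|
| Polytope | $\min\{m,\ m^{1/3}n^{4/3},\ n^2\}$ | $n$ | $\min\{\sqrt{mn},\ n^{3/2}\}$ |
| Spectrahedron | $\psi^*nk$ | $n$ | $n\sqrt{\min\{k,n\}}$ |
| Hyperbolic barrier | $n^2\nu_h$ | $n\nu_h$ | $n\nu_h$ |
| Self-concordant barrier | $n^3\nu_s^2$ | $n\nu_s^2$ | $n^{3/2}\nu_s^2$ |

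Our chain is not the Dikin walk. A change is necessary, because the hyperbolic term in [N] is tight for that walk.

**Proposition 2.** For every $n\ge7$ and even $\nu_h\ge4$ there is a body with a hyperbolic barrier of degree $\nu_h$ on which the Gaussian Dikin walk, with any step size, needs $\Omega(n^2\nu_h)$ steps from some $2$-warm start.

**Scope.** For polytopes with $m=\tilde O(n)$ we match [GSTY]. Our chain is tuned to $\varepsilon$, and our cold-start guarantees are in total variation only. The table concerns barrier methods. Membership-oracle methods use $\tilde O(n^2)$ cheaper queries per sample once the body has been rounded [JLLV], and may be preferable when $\kappa>n^2$.

### Method and credit

The proximal sampler [LST, KVZ] observes the current point with Gaussian noise and resamples it from the posterior. We want the noise to fit the geometry at the current point, but a covariance that depends on that point makes the posterior non-Gaussian.

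Instead we make logarithmically many observations, and choose each covariance from the *previous observation*. The likelihood then stays exactly Gaussian. By following the segment from the origin to the current point, the observations find the right local geometry.

Adaptive Gaussian observations underlie Eldan's stochastic localization [E]. We also use a form of Lovász's cross-ratio isoperimetry [Lo], the concentration idea of Fan, Yuan and Chen [FYC], and cooling schedules in the style of [LV, CV, KV, GSTY]. The weight iteration in Section 5 is a matrix form of that of Cohen, Cousins, Lee and Yang [CCLY], following Zhao's multiplicative gradient method [Z]. Matrix Lewis weights also appear, for optimization, in [MLS].

## 2. A general mixing theorem

For $x\in K$, let $|\cdot|_x$ be the norm whose open unit ball is $(K-x)\cap(x-K)$. Write $\|h\|_A^2=h^TAh$.

Call a family of seminorms $(N_x)_{x\in K}$ *monotone* if
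$$N_{\theta x+(1-\theta)y}\le\theta^{-1}N_x\qquad(x\in K,\ y\in\bar K,\ 0<\theta\le1).$$
The family $|\cdot|_x$ is monotone by convexity. Constant families are monotone too.

**Lemma 3.** Let $N$ be monotone and $x\in K$.

- (a) If $|z-x|_x\le r<1$, then $z\in K$ and $(1+r)^{-1}N_x\le N_z\le(1-r)^{-1}N_x$.
- (b) $N_{ax}\le N_x/a$ for $0<a\le1$, and $N_{a'x}\le\frac{1-a}{1-a'}N_{ax}$ for $0\le a\le a'<1$.
- (c) $N_0\le(1+s)N_x$.
- (d) If $x\in aK$ with $0<a<1$, then $N_x\le2N_{ax}$.

*Proof.* For (a), the points $y_\pm=x\pm(z-x)/r$ lie in $\bar K$, and $z=(1-r)x+ry_+$ and $x=(z+ry_-)/(1+r)$. For (b), write $ax$ as a combination of $x$ and $0$, and $a'x$ as a combination of $ax$ and $x$. For (c) and (d), use $0=(x+s(-x/s))/(1+s)$ and $x=(ax+a(x/a))/(1+a)$. ∎

A *potential* is either $U=0$, or a function $U\in C^2(K)$ with $\nabla^2U\succ0$ and $\nabla U(0)=0$ whose Hessian norms are monotone. Nonzero potentials are needed only for cold starts. Put $\pi_U\propto e^{-U}\mathbf 1_K$, and define the monotone family
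$$N^U_x(h)^2=|h|_x^2+\|h\|^2_{\nabla^2U(x)}.$$
Since $U(ax)\le U(x)$ for $0\le a\le 1$, a change of variables gives
$$\pi_U(aK)\ge a^n.\tag{1}$$

**Definition.** A *$\kappa$-field for $U$*, where $\kappa\ge1$, is a measurable map $Q$ from $K$ to positive definite matrices such that, for every $c\in K$:

- **(F1)** $\mathbb E|G|_c\le1$ for $G\sim\mathcal N(0,Q(c)^{-1})$;
- **(F2)** $\|h\|_{Q(c)}^2\le\kappa N^U_c(h)^2$ for all $h$;
- **(F3)** $Q(c)\succeq\sqrt n\,\nabla^2U(c)$.

By Jensen's inequality, (F1) is preserved when $Q$ increases. Conditioning on the component of $G$ along $h$ gives the first bound below, and Gaussian concentration then gives the second:
$$|h|_c\le2\|h\|_{Q(c)},\qquad \mathbb P(|G|_c>1+t)\le e^{-t^2/8}.\tag{2}$$

**Theorem 4.** Let $Q$ be a $\kappa$-field for $U$. Let $M\ge1$, $\varepsilon\in(0,1/2)$ and $L=C\log(2ns\kappa M/\varepsilon)$. There is a $\pi_U$-reversible kernel $P$ such that
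$$\|\mu P^t-\pi_U\|_{TV}\le\varepsilon\qquad\text{for all }t\ge C\kappa L^3$$
whenever $\|d\mu/d\pi_U\|_{L^2(\pi_U)}\le M$. A step uses $O(L)$ evaluations of $Q$, $U$ and $\nabla U$, membership tests, and Gaussian draws.

## 3. The chain

Let $\tau=C_1L$ and $T=\lceil C_2L\rceil$ for large absolute constants $C_1,C_2$. Put
$$a_0=0,\qquad a_j=\frac{2^{j-1}}{2^{j-1}+s}\quad(j\ge1).$$
Then $a_1=1/(1+s)$. For $j\ge1$ we have $a_{j+1}\le2a_j$ and $1-a_j\ge(1-a_{j-1})/2$. Let $J$ be minimal with $1-a_{J-1}\le e^{-2L}$. Then $J=O(L)$, $a_J\ge1/2$ and $1-a_{J-1}\ge e^{-2L}/2$.

One step from $x$ has two stages.

**Observe.** Set $c_0=0$. For $j=1,\dots,J$, put
$$A_j=\tau a_j^2Q(c_{j-1})\quad\text{and draw}\quad z_j\sim\mathcal N(x,A_j^{-1}).$$
If $j<J$, set $c_j=a_jz_j$ when this point lies in $\frac{1+a_j}2K$, and set $c_j=0$ otherwise. Write
$$Y=(z_1,\dots,z_J),\qquad A=\sum_jA_j,\qquad b=\sum_jA_jz_j.$$

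**Resample.** Let $v=\nabla U(z_J)$ if $z_J\in K$, and $v=0$ otherwise. Put
$$\gamma=\mathcal N(A^{-1}(b-v),A^{-1}),\qquad R(u)=U(u)-v^Tu.$$
Starting at $u=x$, repeat $T$ times: draw $u'\sim\gamma$ and, if $u'\in K$, move to it with probability $\min\{1,e^{R(u)-R(u')}\}$.

When $U=0$, every proposal that lands in $K$ is accepted.

Each $A_j$ is a function of $z_1,\dots,z_{j-1}$ alone. Hence the density of $Y$ given $x$ has the form
$$q_x(Y)=q_0(Y)\exp\left(b^Tx-\tfrac12x^TAx\right).\tag{3}$$
If $X\sim\pi_U$, the law of $X$ given $Y$ is therefore $\pi^Y\propto\mathbf 1_Ke^{-R}\gamma$. The second stage is a Metropolis chain reversible for $\pi^Y$, so $P$ is reversible for $\pi_U$.

Let $\bar P$ be the ideal kernel, whose second stage is an exact draw from $\pi^Y$.

## 4. Proof of Theorem 4

### 4.1 The observations track the geometry

Write $\mathbb P_x,\mathbb E_x$ for the law of $Y$ given $x\in K$. Let $\mathcal G$ be the event that
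$$|a_j(z_j-x)|_{c_{j-1}}\le1/48\qquad(1\le j\le J).$$
Given the past, $a_j(z_j-x)$ is a centered Gaussian with precision $\tau Q(c_{j-1})$. By (2), $\mathbb P_x(\mathcal G^c)\le e^{-6L}$ when $C_1$ is large.

**Lemma 5.** Let $N$ be monotone.

- (a) Always, $N_{c_j}\le4e^{2L}N_0\le4e^{3L}N_x$ for $0\le j<J$.
- (b) On $\mathcal G$, $a_jN_{c_{j-1}}\le4N_x$ for $1\le j\le J$.
- (c) On $\mathcal G$, if $x\in a_{J-1}K$, then $N_x\le3N_{c_{J-1}}$.

*Proof.* Every $c_j$ lies in $(1-e^{-2L}/4)K$, so (a) follows from Lemma 3(b,c).

We claim that on $\mathcal G$,
$$|c_j-a_jx|_{a_jx}\le1/2\qquad(0\le j<J).\tag{4}$$
This is trivial for $j=0$. If it holds for $j-1$, then Lemma 3(a,b) gives
$$|\cdot|_{a_jx}\le2|\cdot|_{a_{j-1}x}\le3|\cdot|_{c_{j-1}}.$$
Thus $|a_jz_j-a_jx|_{a_jx}\le1/2$. So $a_jz_j$ is the midpoint of $a_jx$ and a point of $\bar K$, and it lies in $\frac{1+a_j}2K$. Hence $c_j=a_jz_j$, which proves (4).

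For $j\ge2$, (4) gives $a_jN_{c_{j-1}}\le2a_jN_{a_{j-1}x}\le4N_x$. For $j=1$, Lemma 3(c) gives $a_1N_0\le N_x$. This proves (b). Part (c) follows from (4) and Lemma 3(a,d). ∎

Use (F2), with (b) on $\mathcal G$ and (a) on its complement. This gives
$$\mathbb E_x\,h^TAh\le32J\tau\kappa\,N^U_x(h)^2\qquad\text{for all }x\in K.\tag{5}$$
Part (a) also shows that $A$ is bounded uniformly in $Y$.

### 4.2 A Poincaré inequality

Let $N_x^*$ be the norm dual to $N_x^U$.

**Lemma 6.** For bounded $g\in C^1(K)$,
$$\operatorname{Var}_{\pi_U}g\le17\int N_x^*(\nabla g(x))^2\,d\pi_U(x).$$

*Proof.* We use two standard results.

- *Localization* [KLS, §2]. If $g_1,g_2$ are continuous on a convex body, with $\int g_1>0$ and $\int g_2=0$, then the same relations hold on some segment in the body, weighted by the $(n-1)$st power of a nonnegative affine function.
- *Brascamp–Lieb* [BL]. For a density $e^{-V}$ on a convex domain with $\nabla^2V\succ0$, we have $\operatorname{Var}f\le\mathbb E\|\nabla f\|^2_{(\nabla^2V)^{-1}}$.

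It suffices to prove the lemma for $\pi_U$ conditioned on $a\bar K$, with the norms unchanged, and then let $a\uparrow1$. Center $g$, and apply localization to $(g^2-17N_x^*(\nabla g)^2)e^{-U}$ and $ge^{-U}$. This reduces the claim to a segment $x_t=x_0+th\in K$, $0\le t\le1$. The segment carries a probability density $\rho=e^{-V}$ with
$$V''(t)\ge w_2(t):=h^T\nabla^2U(x_t)h.$$

Put $f(t)=g(x_t)$, $d(t)=\min\{t,1-t\}$ and $w_1=d^{-2}$. Since $|h|_{x_t}\le1/d(t)$, it is enough to show
$$\operatorname{Var}_\rho f\le17\int\frac{f'^2}{w_1+w_2}\,\rho.\tag{6}$$

Let $\Gamma$ be the distribution function of $\rho$. The function $-\log(1-\Gamma)$ is convex and vanishes at $0$, so
$$\frac{t\rho}{1-\Gamma}\ge-\log(1-\Gamma)\ge\Gamma.$$
Together with the reflected inequality, this gives $d\cdot\rho\ge\Gamma(1-\Gamma)\ge\frac12\min\{\Gamma,1-\Gamma\}$. If $\varphi\in C^1[0,1]$ vanishes at the median, then
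$$\int\varphi^2\rho\le2\int|\varphi\varphi'|\min\{\Gamma,1-\Gamma\}\le4\int|\varphi\varphi'|\,d\cdot\rho.$$
By Cauchy–Schwarz, every $\varphi\in C^1[0,1]$ satisfies $\operatorname{Var}_\rho\varphi\le16\int(\varphi'^2/w_1)\rho$.

Split $f=f_1+f_2$ with $f_i'=f'w_i/(w_1+w_2)$, and put $I_i=\int f'^2w_i(w_1+w_2)^{-2}\rho$. Then $\operatorname{Var}f_1\le16I_1$. Also $\operatorname{Var}f_2\le I_2$, by Brascamp–Lieb, or trivially if $U=0$. Hence
$$\operatorname{Var}f\le(4\sqrt{I_1}+\sqrt{I_2})^2\le17(I_1+I_2),$$
which is (6). ∎

### 4.3 The spectral gap of the ideal chain

**Lemma 7.** On mean-zero functions in $L^2(\pi_U)$, we have $\|\bar P\|\le\Lambda/(1+\Lambda)$, where $\Lambda=544J\tau\kappa=O(\kappa L^2)$.

*Proof.* Put $\xi=b-Ax$. By (3),
$$q_{x+h}/q_x=\exp\left(h^T\xi-\tfrac12h^TAh\right).$$
This ratio has $\mathbb P_x$-mean $1$ for every $h$. Since $A$ is bounded, $\xi$ has all exponential moments, and we may differentiate under the expectation. We get $\mathbb E_x\xi=0$ and $\mathbb E_x\xi\xi^T=\mathbb E_xA$.

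For bounded measurable $\phi$, the function $g(x)=\mathbb E_x\phi(Y)$ is likewise smooth, with $h^T\nabla g(x)=\operatorname{Cov}_x(\phi,h^T\xi)$. Cauchy–Schwarz and (5) give
$$N_x^*(\nabla g(x))^2\le32J\tau\kappa\operatorname{Var}_x\phi.$$
Take $X\sim\pi_U$. Lemma 6 and the law of total variance yield
$$\operatorname{Var}g(X)\le\Lambda\big(\operatorname{Var}\phi(Y)-\operatorname{Var}g(X)\big).$$
So the operator $\mathcal T:\phi\mapsto\mathbb E[\phi(Y)\mid X]$ has squared norm at most $\Lambda/(1+\Lambda)$ on mean-zero functions. Finally, $\bar P=\mathcal T\mathcal T^*$. ∎

### 4.4 The implemented chain is close to the ideal chain

Because $A$ depends on the noise, the mean of $\gamma$ need not be a Gaussian perturbation of $x$. We avoid estimating this mean by using isoperimetry.

**Lemma 8.** Let $\Delta(x)=\|P(x,\cdot)-\bar P(x,\cdot)\|_{TV}$. Then $\int\Delta\,d\pi_U\le CLe^{-L}$.

*Proof.* Take $X\sim\pi_U$. Write $c=c_{J-1}$ and $z=z_J$, and define the convex sets
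$$D_r=\left\{u:\ |u-z|_c\le r/12,\ \ \|u-z\|_{A_J}\le8r\sqrt{nL}\right\}.$$
They depend only on $Y$. Since $A\succeq A_J\succeq\tau Q(c)/4$, (2) gives
$$D_{1/2}+\{h:\|h\|_A\le1\}\subseteq D_1.\tag{7}$$

Let $\mathcal E$ be the event that $\mathcal G$ holds, $X\in a_{J-1}K$, and $\|z-X\|_{A_J}\le4\sqrt{nL}$. On $\mathcal E$ we have $X\in D_{1/2}$. By (1) and the chi-square tail bound, $\mathbb P(\mathcal E^c)\le3e^{-L}$.

Put $\beta(Y)=\mathbb P(\mathcal E^c\mid Y)$. Then $\beta\le1/3$ except with probability $9e^{-L}$. Fix such a $Y$.

*Step 1: $R$ is nearly flat on $D_1$.* Choose $x$ such that $(x,Y)\in\mathcal E$. For $u\in D_1$, Lemma 5(c) gives $|u-x|_x\le3|u-x|_c\le3/8$. Thus $D_1\subset K$. By Lemma 3(a), Lemma 5(c) and (F3),
$$\nabla^2U(u)\preceq4\nabla^2U(x)\preceq36\nabla^2U(c)\preceq\frac{144}{\tau\sqrt n}A_J.$$
Since $\nabla R(z)=0$, on $D_1$ we have
$$\|\nabla R\|_{A^{-1}}\le\|\nabla R\|_{A_J^{-1}}\le1152\sqrt L/\tau\le(2L)^{-1/2}.$$
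Let $\tilde R$ be the supremum of the tangent planes of $R$ at points of $D_1$. It is convex, equals $R$ on $D_1$, and is $(2L)^{-1/2}$-Lipschitz on $\mathbb R^n$ for $\|\cdot\|_A$.

*Step 2: a set that is large for both $\gamma$ and $\pi^Y$.* Let $\tilde\gamma\propto e^{-\tilde R}\gamma$, and let $\Phi$ be the standard normal distribution function. As $\tilde R$ is convex, the Bakry–Ledoux isoperimetric inequality [BaL] applies: a set of $\tilde\gamma$-measure $\Phi(t)$ has an $r$-neighborhood, in $\|\cdot\|_A$, of measure at least $\Phi(t+r)$.

Write $\tilde\gamma(D_1)=\Phi(t)$. The measures $\tilde\gamma$ and $\pi^Y$ are proportional on $D_1$, so (7) gives
$$\frac{\Phi(t-1)}{\Phi(t)}\ge\frac{\tilde\gamma(D_{1/2})}{\tilde\gamma(D_1)}=\frac{\pi^Y(D_{1/2})}{\pi^Y(D_1)}\ge\frac23.$$
The left side increases with $t$ and is below $0.6$ at $t=1$. Hence $\tilde\gamma(D_1)\ge\Phi(1)>0.8$.

Let $r_0$ be a $\tilde\gamma$-median of $\tilde R$. The same isoperimetric inequality gives $\tilde\gamma(|\tilde R-r_0|>r)\le e^{-Lr^2}$. In particular $\int e^{\tilde R-r_0}d\tilde\gamma\le C$. The set $\Omega=D_1\cap\{|\tilde R-r_0|\le1\}$ therefore satisfies $\tilde\gamma(\Omega)\ge1/2$, and
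$$\pi^Y(\Omega^c)\le\beta+2e^{-L},\qquad \gamma(\Omega)=\frac{\int_\Omega e^{\tilde R-r_0}d\tilde\gamma}{\int e^{\tilde R-r_0}d\tilde\gamma}\ge p_0,$$
where $p_0>0$ is absolute.

*Step 3: coupling.* Start two copies of the Metropolis chain independently from $\pi^Y$. Give them the same proposals and the same uniform variables for acceptance. Whenever both are in $\Omega$, they coalesce in the next move with probability at least $p_0e^{-2}$. Both are stationary, so they differ after $T$ moves with probability at most
$$2T(\beta+2e^{-L})+(1-p_0e^{-2})^T.$$
The second copy ends with law $\pi^Y$, independently of the first copy's starting point. So this expression bounds the average total variation error of the second stage, given $Y$. Averaging over $Y$ proves the lemma. ∎

### 4.5 Conclusion

The densities of all $\mu P^i$ have $L^2(\pi_U)$-norm at most $M$. Telescope $P^t-\bar P^t$, and use Cauchy–Schwarz with $\Delta^2\le\Delta$. Lemmas 7 and 8 give
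$$\|\mu P^t-\pi_U\|_{TV}\le Me^{-t/(1+\Lambda)}+tM\sqrt{CLe^{-L}}.$$
At $t=\lceil(1+\Lambda)\log(2M/\varepsilon)\rceil$, both terms are at most $\varepsilon/2$ if the constant in $L$ is large. The distance cannot increase afterwards, because $\pi_U$ is stationary. This proves Theorem 4. ∎

## 5. Constructing fields

Let $U=0$. For a piece $K_i$ of $K$, possibly unbounded, let $|\cdot|_{x,i}$ be its local seminorm. Then $|h|_x=\max_i|h|_{x,i}$.

Call $Q_i(x)\succeq0$ *$\kappa_i$-adequate* if

- $\|h\|^2_{Q_i(x)}\le\kappa_i|h|_{x,i}^2$ for all $h$, and
- $\mathbb E|G|_{x,i}\le1$ for every centered Gaussian $G$ with precision at least $Q_i(x)$.

With at most four pieces, $Q=16\sum_iQ_i$ is a $(16\sum_i\kappa_i)$-field. It is positive definite because a vector in its kernel would have $|h|_x=0$.

### Barriers

A self-concordant barrier with parameter $\nu_s\ge1$ satisfies $|h|_{x,s}\le\|h\|_{\nabla^2F_s(x)}\le C\nu_s|h|_{x,s}$ [NN]. If $G$ has precision at least $n\nabla^2F_s$, then $\mathbb E\|G\|^2_{\nabla^2F_s}\le1$. So $n\nabla^2F_s$ is $O(n\nu_s^2)$-adequate.

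For a hyperbolic barrier, write $p(x+th)=p(x)\prod_i(1+t\lambda_i)$ with real $\lambda_i$. Then $|h|_{x,h}=\max_i|\lambda_i|$ and $\|h\|^2_{\nabla^2F_h}=\sum_i\lambda_i^2$. So $n\nabla^2F_h$ is $n\nu_h$-adequate.

For linear inequalities, $|h|_{x,\ell}$ is the largest relative change of a slack. If $G$ has precision at least $2\log(2m)\nabla^2F_\ell$, each relative change has variance at most $1/(2\log 2m)$. So this matrix is $2m\log(2m)$-adequate.

### Explicit linear and semidefinite constraints

For these constraints we can remove the polynomial dependence on $m$ and $k$.

**Lemma 9.** For $K_d$, a $2en\log(2k)$-adequate matrix can be computed in $O(\log 2k)$ iterations of the update (8) below.

*Proof.* Fix $x$, and put $B_i=S(x)^{-1/2}S_iS(x)^{-1/2}$ and $B(h)=\sum_ih_iB_i$. Then $|h|_{x,d}=\|B(h)\|_{\rm op}$. Pass to the quotient by $\ker B$, and remove the common kernel of the $B_i$. This only decreases $n$ and $k$, so we may assume that both kernels are trivial.

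For $W\succ0$, define the positive definite matrices
$$\mathcal Q(W)_{ij}=\operatorname{tr}(WB_iB_j),\qquad V(W)=\sum_{i,j}(\mathcal Q(W)^{-1})_{ij}B_iB_j.$$
Note that $\operatorname{tr}(WV(W))=n$.

The map $W\mapsto\log V(W)$ is convex in the semidefinite order. To see this, let $\mathbf B$ be the $nk\times k$ matrix obtained by stacking the $B_i$. Then $V(W)=\mathbf B^T(\mathcal Q(W)\otimes I)^{-1}\mathbf B$, so
$$u^TV(W)^{-1}u=\min\{y^T(\mathcal Q(W)\otimes I)y:\ \mathbf B^Ty=u\}.$$
This is a minimum of linear functions of $W$, so $V(W)^{-1}$ is concave. The claim follows because the matrix logarithm is operator monotone and operator concave.

Start from $W_0=(n/k)I$ and iterate
$$W_{t+1}=\exp\big(\log W_t+\log V(W_t)\big).\tag{8}$$
The Golden–Thompson inequality gives $\operatorname{tr}W_{t+1}\le\operatorname{tr}(W_tV(W_t))=n$. Let $r=\lceil\log 2k\rceil$ and $\bar W=\frac1r\sum_{t<r}W_t$. By convexity and telescoping,
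$$\log V(\bar W)\preceq\frac1r(\log W_r-\log W_0)\preceq\frac{\log k}rI\preceq I.$$
Thus $\|V(\bar W)\|_{\rm op}\le e$ and $\operatorname{tr}\bar W\le n$.

Take $Q_d=2e\log(2k)\,\mathcal Q(\bar W)$. The first adequacy condition holds because
$$h^T\mathcal Q(\bar W)h=\operatorname{tr}(\bar WB(h)^2)\le n\|B(h)\|^2_{\rm op}.$$
If $G$ has precision at least $Q_d$, then $\mathbb EB(G)^2\preceq V(\bar W)/(2e\log 2k)$. The matrix Gaussian series inequality [T, Theorem 4.1.1] gives the second condition:
$$\mathbb E\|B(G)\|_{\rm op}\le\sqrt{2\log(2k)\,\|\mathbb EB(G)^2\|_{\rm op}}\le1.\qquad∎$$

An iteration uses $O(nk^\omega+n^{\omega-1}k^2+n^\omega)$ operations and $O(1)$ eigendecompositions. Linear inequalities are the diagonal case with $k=m$. There (8) is a leverage-score computation, which costs $O(mn^{\omega-1}+n^\omega)$.

### Proof of the warm-start claims

Use Lemma 9 for $K_\ell$ and $K_d$, and the barrier Hessians for $K_h$ and $K_s$. This gives an $\tilde O(\kappa)$-field. For part 4, the barrier estimates above show that $C\log(m+2)\nabla^2(F_\ell+nF_h+n^2F_s)$ is an $\tilde O(\nu_N)$-field.

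Theorem 4 now gives the total variation bounds. The density $f_t$ of the chain relative to $\pi$ remains at most $M$, so $\|f_t-1\|_2^2\le M\|f_t-1\|_1$. Running to accuracy $\varepsilon^2/(2M)$ gives the $L^2$ bounds. ∎

## 6. Cold starts

Let $Q_0$ be an $\tilde O(\kappa)$-field for $U=0$ from Section 5. In part 4, read $\nu_N$ for $\kappa$. In both cases $\kappa\ge n$, since $K$ is bounded.

### 6.1 The cooling schedule

Let $\psi$ be a nonzero potential with $\psi(0)=0$. Put $H=\nabla^2\psi(0)$ and $\varrho=\sup_K\|x\|_H$, and assume $|\cdot|_0\le\|\cdot\|_H$. Write $Z(\alpha)=\int_Ke^{-\alpha\psi}$.

The function $\alpha^nZ(\alpha)=\int_{\alpha K}e^{-\alpha\psi(y/\alpha)}dy$ is nondecreasing. It is also log-concave by Prékopa's theorem, since $\alpha\psi(y/\alpha)$ is jointly convex. Therefore
$$\mathbb E_{\pi_{\alpha\psi}}[\alpha\psi]\le n,\qquad(\log Z)''(\alpha)\le n/\alpha^2.\tag{9}$$

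**Start.** Take $\alpha_0=Cn^3/\varepsilon^5$. By Lemma 3(a), $\psi(x)=\frac12\|x\|_H^2+O(\|x\|_H^3)$ when $\|x\|_H\le1/2$. So on the ellipsoid $\alpha_0\|x\|_H^2\le4n/\varepsilon$, the functions $\alpha_0\psi$ and $\frac{\alpha_0}2\|x\|_H^2$ differ by at most $\varepsilon$. Outside it, both are at least $n/\varepsilon$ by convexity. By (9) and Markov's inequality, $\pi_{\alpha_0\psi}$ is within $O(\varepsilon)$ of $\mathcal N(0,(\alpha_0H)^{-1})$ in total variation. We start from this Gaussian, replacing a draw outside $K$ by $0$.

**Phases.** Suppose $D_\alpha\ge1$ satisfies
$$(\log Z)''(\beta)\le D_\alpha/\alpha'^2\qquad\text{whenever }\alpha'\le\min\{\alpha,\beta\}.\tag{10}$$
By (9), $D_\alpha=n$ always qualifies. Move from $\alpha$ to $\alpha'=\alpha/(1+D_\alpha^{-1/2})$. Then
$$\left\|\frac{d\pi_{\alpha\psi}}{d\pi_{\alpha'\psi}}\right\|^2_{L^2(\pi_{\alpha'\psi})}=\frac{Z(2\alpha-\alpha')Z(\alpha')}{Z(\alpha)^2}\le\exp\frac{(\alpha-\alpha')^2D_\alpha}{\alpha'^2}=e.$$
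If $D_\alpha$ is nondecreasing in $\alpha$, halving $\alpha$ takes $O(\sqrt{D_\alpha})$ phases.

**End.** Once $\alpha\le(n\varrho)^{-2}$, move directly to $\pi$. The set $(1-\frac1{2n})K$ has at least half the volume of $K$. On it, Lemma 3(b) gives $\nabla^2\psi\preceq4n^2H$, and hence $\alpha\psi\le2$. So $d\pi_{\alpha\psi}/d\pi\le2e^2$.

In each phase, apply Theorem 4 with $M=O(1)$ and with accuracy $\varepsilon$ divided by the number of phases. Markov kernels contract total variation, so the errors add up to $O(\varepsilon)$. There are $O(\log(n\varrho/\varepsilon))$ halvings in all.

For $U=\alpha\psi$, the matrix
$$Q_0+\sqrt n\,\nabla^2U\tag{11}$$
is an $\tilde O(\kappa)$-field. So every phase can be done in $\tilde O(\kappa)$ steps.

### 6.2 Proof of part 2 and the cold-start claim of part 4

Take $\psi(x)=2x^TQ_0(0)x$. By (2), $|\cdot|_0\le\|\cdot\|_H$. Since $|x|_0\le s$ on $K$, we have $\varrho=\tilde O(s\sqrt\kappa)$. With $D_\alpha=n$ there are $\tilde O(\sqrt n)$ phases, each of $\tilde O(\kappa)$ steps. ∎

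### 6.3 Proof of part 3

Let $F=F_\ell+nF_d+nF_h$. It is a self-concordant barrier with parameter at most $\nu$, so $\|\nabla F\|^2_{(\nabla^2F)^{-1}}\le\nu$.

Its Hessian norms are monotone. Indeed, Güler [G, §6] proved that a hyperbolic barrier $f$ satisfies $D^3f(x)[y,h,h]\le0$ for $x,y$ in its cone. By homogeneity,
$$\nabla^2f(\theta x+(1-\theta)y)\preceq\nabla^2f(\theta x)=\theta^{-2}\nabla^2f(x).$$
Each of $F_\ell,F_d,F_h$ is an affine restriction of such a barrier.

Standard path following [NN, Chapter 3] finds, in $O(\sqrt\nu\log(2\nu s))$ Newton steps from $0$, a point with Newton decrement at most $1/(C\nu)$. Make this point the origin. Then $K$ contains the unit Dikin ellipsoid at $0$ and lies in its $O(\nu)$-dilate. Thus $s,\varrho=O(\nu)$ and, for large $C$, $|\nabla F(0)^Tx|\le1$ on $K$.

Take
$$\psi(x)=F(x)-F(0)-\nabla F(0)^Tx.$$
Every unit Dikin ellipsoid lies in $\bar K$, so $\|\nabla F(0)\|_{(\nabla^2F(x))^{-1}}\le1$ for all $x\in K$. Hence $\|\nabla\psi\|^2_{(\nabla^2\psi)^{-1}}\le4\nu$. Brascamp–Lieb gives
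$$(\log Z)''(\alpha)=\operatorname{Var}_{\pi_{\alpha\psi}}\psi\le4\nu/\alpha.$$
So (10) holds with $D_\alpha=\min\{n,1+4\alpha\nu\}$.

There is now a second field for $U=\alpha\psi$:
$$C\log(m+2)\nabla^2F+\sqrt n\,\nabla^2U=\left(\frac{C\log(m+2)}\alpha+\sqrt n\right)\nabla^2U.$$
It satisfies (F1) by Section 5, and its parameter is $\tilde O(\alpha^{-1}+\sqrt n)$. In each phase, use the better of this field and (11). Up to logarithms, a halving of $\alpha$ then costs
$$\sqrt{D_\alpha}\left(\sqrt n+\min\{\kappa,\alpha^{-1}\}\right)\le n+\kappa+2\sqrt{\alpha\nu}\sqrt{\kappa/\alpha}=O(\sqrt{\kappa\nu})$$
steps, because $n\le\kappa\le2\nu$. This completes the proof of Theorem 1. ∎

## 7. Proof of Proposition 2

Put $d=n-1$ and $\nu_h=2r+2$. On $\{x\in\mathbb R^d:\|x\|<1\}\times(-1,1)$, take the hyperbolic barrier
$$F(x,t)=-\log(1-\|x\|^2)-r\log(1-t^2).$$
For a step size $\eta>0$, the Dikin walk proposes $(x,t)+\sqrt\eta\,(w,w_0)$, where $(w,w_0)$ is a centered Gaussian with precision $\nabla^2F(x,t)$. It then applies a Metropolis filter. Call its kernel $P_D$, lazy or not.

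Let $u=1-\|x\|^2$, and let $w_\perp$ be the component of $w$ orthogonal to $x$. Given $(x,t)$, the variables $w_0$, $x^Tw$ and $w_\perp$ are independent, with
$$\mathbb Ew_0^2\le\frac1{2r},\qquad\mathbb E(x^Tw)^2\le\frac{u^2}4,\qquad\|w_\perp\|^2\sim\frac u2\chi^2_{d-1}.$$
A proposal with $\|x+\sqrt\eta\,w\|\le\|x\|$ must satisfy $\eta\le4(x^Tw)^2/\|w_\perp\|^4$. For a stationary step $(x,t)\to(x',t')$, reversibility therefore gives
$$\mathbb E(t'-t)^2\le2\,\mathbb E\big[(t'-t)^2\mathbf 1_{\|x'\|\le\|x\|}\big]\le\frac1r\,\mathbb E\frac{4(x^Tw)^2}{\|w_\perp\|^4}\le\frac4{r(d-3)(d-5)}.$$

Start from the density $1+t$ relative to $\pi$. Since $1-\lambda^j\le j(1-\lambda)$ on $[-1,1]$, the mean of $t$ after $j$ steps is
$$\langle t,P_D^jt\rangle_\pi\ge\frac13-j\langle t,(I-P_D)t\rangle_\pi\ge\frac13-\frac{2j}{r(d-3)(d-5)}.$$
The stationary mean is $0$. So the total variation distance is at least $1/12$ for all $j\le r(d-3)(d-5)/12$. ∎
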